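\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\vol}{vol}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\allowdisplaybreaks

\title[Optimality of the ball for eigenvalue sums]{Global optimality of the ball for sums of Dirichlet eigenvalues in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine for which $n\le \exp(d^{1/3})$ the ball minimizes the sum of the first $n$ Dirichlet eigenvalues among all open subsets of $\R^d$ of given volume, for every sufficiently large $d$. It does so exactly when $n$ closes an eigenvalue cluster of the ball, and it is then the only minimizer. For these $n$ we prove a stability inequality with the optimal power of the asymmetry and a constant of the optimal order $1/d$, uniformly in $n$.
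\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Let $\Omega\subset\R^d$ be an open set of finite measure, and let $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots$ be the eigenvalues of its Dirichlet Laplacian, repeated according to multiplicity. This paper is about the problem
\begin{equation}\label{eq:problem}
\inf\Big\{\sum_{k=1}^n\lambda_k(\Omega)\,:\,\Omega\subset\R^d\text{ open},\ |\Omega|=1\Big\}.
\end{equation}
Minimizers exist among quasi-open sets \cite{Bucur,MP}. For $n=1$ they are balls, by the Faber--Krahn inequality. Baur \cite{Baur} observed that the ball is a critical shape of \eqref{eq:problem} precisely when its $n$-th and $(n+1)$-st eigenvalues differ, and raised the question whether it is then a minimizer. His second variation formulas show that in dimensions two and three it is often a saddle point. We are not aware of a published proof that the ball solves \eqref{eq:problem} for any $n\ge2$ and $d\ge 2$. Even the case $d=2$, $n=3$, which would follow from a conjecture in \cite{Henrot}, is open. Here we show that in high dimensions criticality does imply global minimality, in a range of $n$ that grows faster than every power of $d$.

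Earlier results on \eqref{eq:problem} and its relatives are asymptotic in $n$, local, or perturbative. Freitas \cite{Freitas} found the leading behavior of the infimum as $n\to\infty$. Larson \cite{Larson} proved asymptotic optimality of the ball among convex sets; see \cite{FL} for recent work on Riesz means. For single eigenvalues, Wolf and Keller \cite{WK} showed that the disk locally minimizes $\lambda_3$, and Dai and Zhao \cite{DZ} showed that the ball locally minimizes $\lambda_{d+1}$ in every dimension. Berger \cite{Berger} ruled out the disk for all $\lambda_k$ with $k\ge5$.

The closest global result is due to Bucur, Lamboley, Nahon and Prunier \cite{BLNP}, and builds on the quantitative Faber--Krahn inequality of \cite{BDV}. They bound the change of the sum over a complete cluster by a multiple of the Faber--Krahn deficit. It follows that the ball minimizes $\lambda_1+\varepsilon(\lambda_2+\dots+\lambda_n)$ for critical $n$ and sufficiently small $\varepsilon=\varepsilon(d,n)$. Their constants come from free boundary regularity and are not explicit, whereas \eqref{eq:problem} requires $\varepsilon=1$.

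\subsection{Main results}
Let $\B$ be the unit ball of $\R^d$. As in \cite{Baur}, we use the scale invariant sums
\[
S_n(\Omega):=|\Omega|^{2/d}\sum_{k=1}^n\lambda_k(\Omega).
\]

\begin{theorem}[Global optimality of the ball]\label{thm:main}
There is $d_0\in\mathbb N$ such that the following holds for all $d\ge d_0$ and $n\le\exp(d^{1/3})$.
\begin{enumerate}
\item If $\lambda_n(\B)=\lambda_{n+1}(\B)$, then the ball does not minimize $S_n$.
\item If $\lambda_n(\B)<\lambda_{n+1}(\B)$, then $S_n(\Omega)\ge S_n(\B)$ for every non-empty open set $\Omega\subset\R^d$ of finite measure. Equality holds only if $\Omega$ is a ball up to a null set.
\end{enumerate}
\end{theorem}

Part (1) is Baur's observation, and part (2) is new. The indices in (2) are
\[
1,\qquad d+1,\qquad \frac{d(d+3)}2,\qquad\dots,\qquad \binom{d+l-1}{l}+\binom{d+l-2}{l-1},\qquad\dots,
\]
so the theorem covers a number of clusters of order $d^{1/3}/\log d$. Up to the logarithm, these are all the clusters below the second radial eigenvalue of the ball. Beyond that point, clusters with different numbers of radial nodes start to interlace.

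We obtain (2) from a quantitative inequality. The Fraenkel asymmetry $\A(\Omega)$ is the minimum of $|\Omega\triangle B|/|\Omega|$ over all balls $B$ with $|B|=|\Omega|$.

\begin{theorem}[Stability]\label{thm:stab}
There is an absolute constant $c>0$ such that, in case (2) of Theorem \ref{thm:main},
\[
S_n(\Omega)\ge S_n(\B)\Big(1+\frac cd\,\A(\Omega)^2\Big).
\]
For each such $d$ and $n$, the exponent $2$ cannot be lowered, and the inequality fails if $c>\pi^2/4$.
\end{theorem}

We do not compute $d_0$, and the proof gives no information in dimensions two and three.

The proof has a local and a global part. If $\Omega$ is close to $\B$ in measure, we solve the radial problem on each ray from the center, in the manner of the Born--Oppenheimer approximation. This bounds the Laplacian from below by a Schr\"odinger operator on the sphere whose potential is essentially the logarithm of the volume on the ray. No regularity of $\Omega$ is needed. In high dimensions such a potential moves almost all eigenvalues of a cluster upwards, at least by an amount that does not depend on the cluster (Sections \ref{sec:sphere} and \ref{sec:local}).

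To pass to arbitrary sets, we deform $\Omega$ continuously towards a ball until it enters the local regime. This idea is due to Christ \cite{Christ}, and it was used to obtain dimension-sharp stability constants in \cite{DEFFL}. The sums $S_n$ need not be monotone along the deformation, so we carry the heat trace instead. Passing from the heat trace back to eigenvalues in the obvious way loses the square root of the number of clusters. We remove this loss, up to logarithms, by means of sum rules (Section \ref{sec:global}).

\section{The spectrum of the ball in high dimensions}

\subsection{High-dimensional framework}
Throughout, $d$ is sufficiently large, $C$ and $c$ are positive absolute constants that may change from line to line, and $o(1)$ refers to $d\to\infty$, uniformly in all other parameters. We put
\[
L:=\lfloor 8d^{1/3}/\log d\rfloor,
\]
and $l$ is an integer with $0\le l\le L$.

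Let $\sigma$ be the uniform probability measure on the unit sphere $\Sp$, and let $\mathcal L=-\Delta_\Sp$. Its eigenvalues are $\Lambda_j=j(j+d-2)$, with spectral projections $P_j$ of rank $m_j$. We write $P_{>j}=\sum_{i>j}P_i$, $P_{<j}=\sum_{i<j}P_i$, $n_j=m_0+\dots+m_j$ and $n_{-1}=0$. Then
\begin{equation}\label{eq:mult}
m_j=(1+o(1))\,n_j=(1+o(1))\,\frac{d^j}{j!}\qquad(j\le L+2).
\end{equation}

The substitution $w(r,\omega)=r^{(d-1)/2}u(r\omega)$ identifies $L^2(\R^d)$, up to a constant factor, with $L^2(dr\,d\sigma)$. On $\Ran P_l$ the Dirichlet integral becomes
\[
h_l[w]=\int_0^\infty\Big(w'^2+\frac{\alpha_l}{r^2}w^2\Big)dr,\qquad \alpha_l=\nu_l^2-\frac14=\alpha_0+\Lambda_l,\qquad \nu_l=\frac d2-1+l.
\]
The eigenvalues of $h_l$ on $H^1_0(0,1)$ are the squared Bessel zeros $j_{\nu_l,p}^2$. Let $\mu_l=j_{\nu_l,1}^2$, and let $\varphi$ be the corresponding positive normalized eigenfunction, extended by zero. We have $j_{\nu,p}=\nu+\gamma_p\nu^{1/3}+O(\nu^{-1/3})$ with $\gamma_1=1.855\ldots$ and $\gamma_2=3.244\ldots$, see \cite[\S10.21]{DLMF}. Hence
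\begin{equation}\label{eq:bessel}
\mu_0\ge d^2/4,\qquad \mu_l\le\alpha_l+2d^{4/3},\qquad j_{\nu_l,2}^2\ge\mu_l+d^{4/3}.
\end{equation}
Since $h_l[\varphi]=\mu_l$, it follows that
\begin{equation}\label{eq:phi}
\|\varphi'\|^2\le 2d^{4/3},\qquad \|\varphi/r\|^2\le 1+Cd^{-2/3}.
\end{equation}
The variational principle and \eqref{eq:phi} for $l=0$ give
\begin{equation}\label{eq:gaps}
ld-1\le\Lambda_l\le\mu_l-\mu_0\le ld+Cd^{2/3}.
\end{equation}
In particular, $\mu_0<\dots<\mu_L$ lie below the second radial eigenvalue. So $\lambda_k(\B)=\mu_l$ exactly for $n_{l-1}<k\le n_l$.

\begin{lemma}\label{lem:profile}
We have $\int_0^s\varphi^2\,dr\ge s^d/3$ for $2/5\le s\le1$. If $l=0$, then $\varphi(r)^2\ge\frac12e^{d/40}\,d\,r^{d-1}$ for $0<r\le1/2$.
\end{lemma}

\begin{proof}
Put $F(r)=\varphi(r)^2/(d\,r^{d-1})$. The product formula for $J_\nu$ and Rayleigh's identity $\sum_pj_{\nu,p}^{-2}=1/(4\nu+4)$ give
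\[
\frac{F'(r)}{F(r)}\le\frac{2l}r-\frac{\mu_l\,r}{\nu_l+1}.
\]
The right side is at most $-d/10$ on $[1/3,1)$, and it is negative on all of $(0,1)$ if $l=0$. Let $Y=\int_0^s\varphi^2$. Monotonicity yields $F(s)\ge1-Y$ and $Y\ge F(s)(s^d-3^{-d})\ge(1-Y)s^d/2$, which proves the first claim. By \eqref{eq:phi}, $\int_{3/4}^1\varphi^2\ge1/2$. Therefore $F(1/2)\ge e^{d/40}F(3/4)\ge e^{d/40}/2$.
\end{proof}

\subsection{The heat trace}
We measure eigenvalues in units of the cluster spacing. For $1\le x\le d^{1/3}$, let
\[
e_k(\Omega):=\frac{\lambda_k(\Omega)-\mu_0}{d},\qquad \tau:=\log\frac dx,\qquad Z(\Omega,x):=\sum_{k\ge1}e^{-\tau e_k(\Omega)}.
\]
Note that $\tau\ge\frac23\log d$ and $(1-e^{-\tau})^{-d}=e^{x+o(1)}$.

\begin{lemma}\label{lem:heat}
If $|\Omega|\le|\B|$, then $Z(\Omega,x)\le2e^x(|\Omega|/|\B|)^{\tau/2}$.
\end{lemma}

\begin{proof}
Let $t=\tau/d$. We use $j_{\nu_j,p}^2\ge j_{\nu_0,p}^2+j(d-1)$ and $m_j\le\binom{d+j-1}j$ to get
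\[
Z(\B,x)\le\big(1-e^{-t(d-1)}\big)^{-d}\sum_{p\ge1}e^{-t(j_{\nu_0,p}^2-\mu_0)}.
\]
The first factor is $e^{x+o(1)}$. The sum is $1+o(1)$, by \eqref{eq:bessel} for $2\le p\le d$ and by $j_{\nu_0,p}^2\ge\alpha_0+\pi^2p^2$ for $p>d$. Luttinger's inequality \cite{Lut,BLL} says that the ball has the largest Dirichlet heat trace among open sets of given volume. With $\varepsilon=|\Omega|/|\B|$, it remains to note that $\varepsilon^{-2/d}\lambda_k(\B)\ge\lambda_k(\B)+\frac d2\log(1/\varepsilon)$.
\end{proof}

When we work with the $l$-th cluster, we always take $x=l+1$. Stirling's formula and \eqref{eq:mult} then give
\begin{equation}\label{eq:stirling}
e^{\tau l+x}\le3\sqrt x\,n_l.
\end{equation}
We call a quantity \emph{negligible} with respect to a small parameter $\varrho$ if it is at most $d^Cn_l(C\varrho)^{c\tau}$. Because $\tau\ge\frac23\log d$, a sum of a fixed number of negligible quantities is at most $n_l\varrho/d^3$ once $\varrho$ is below an absolute constant.

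\section{Schr\"odinger operators on the sphere}\label{sec:sphere}

In this section we study $X+U$, where $U$ is a bounded real function on $\Sp$ and
\[
X:=\frac{\mathcal L-\Lambda_l}{d-2}.
\]
Thus $X=0$ on $\Ran P_l$, $X\ge k$ on $\Ran P_{l+k}$ for $k\ge0$, and $X\ge-l-1$ on the whole space.

\subsection{Trace bounds}
We use the following Gaussian form of the Brascamp--Lieb inequality \cite[Theorem 1]{CDP}. Let $\xi_1,\dots,\xi_q$ be centered, jointly Gaussian vectors. If their joint covariance matrix is at most $p$ times its block diagonal part, then $\mathbb E\prod_if_i(\xi_i)\le\prod_i(\mathbb Ef_i(\xi_i)^p)^{1/p}$ for all $f_i\ge0$.

\begin{lemma}\label{lem:trace}
\begin{enumerate}
\item For bounded $U$, we have $\Tr e^{-\tau(X+U)}\le d\,n_l\big(\int e^{-2U}d\sigma\big)^{\tau/2}$.
\item Let $E\subset\Sp$ be measurable, $s\ge0$ and $\varepsilon>0$. Then $\|\one_Ef\|^2\le\varepsilon\|f\|^2$ on a subspace of $\Ran\one(X\le s)$ of codimension at most $d\,n_l\big(2e^{2s}\sigma(E)^{1/3}/\varepsilon\big)^{\lfloor\tau\rfloor}$.
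\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal N=-\Delta+\xi\cdot\nabla$ be the Ornstein--Uhlenbeck operator for the standard Gaussian measure on $\R^d$. We extend functions on $\Sp$ to be homogeneous of degree zero. For $W\ge0$ on $\Sp$ and an integer $q\ge2$, we claim that
\begin{equation}\label{eq:loop}
\Tr\big(e^{-\tau\mathcal N/q}W\big)^q\le(1-e^{-\tau})^{-d}\,\|W\|_{L^p(\sigma)}^q,\qquad p=\coth\frac{\tau}{2q}.
\end{equation}
By Mehler's formula, the trace equals $(1-e^{-\tau})^{-d}\,\mathbb E\prod_iW(\xi_i)$, where the $\xi_i$ are centered and jointly Gaussian. Their covariances are proportional to $(\theta^{|i-j|}+\theta^{q-|i-j|})I_d$ with $\theta=e^{-\tau/q}$. The row sums of the correlation matrix are $\frac{(1+\theta)(1-\theta^q)}{(1-\theta)(1+\theta^q)}\le p$, and each $\xi_i/|\xi_i|$ has law $\sigma$. This proves \eqref{eq:loop}.

(1) Apply \eqref{eq:loop} to $W=e^{-\tau U/q}$, use the Golden--Thompson inequality, and let $q\to\infty$ through powers of two. Since $p\tau/q\to2$, we get
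\[
\Tr e^{-\tau(\mathcal N+U)}\le(1-e^{-\tau})^{-d}\Big(\int e^{-2U}d\sigma\Big)^{\tau/2}.
\]
The Gaussian mean of $|\xi|^{-2}$ is $1/(d-2)$. So on homogeneous functions of degree zero, the form of $\mathcal N$ is that of $\mathcal L/(d-2)$. By the min-max principle, the last bound also holds for $\mathcal L/(d-2)+U$. Now use $\tau\Lambda_l/(d-2)=\tau l+o(1)$ and \eqref{eq:stirling}.

(2) Let $j=l+\lfloor s\rfloor$ and $q=\lfloor\tau\rfloor$, so that $p\le3$. The even and odd parts of $f$ are restrictions of homogeneous polynomials, of degrees $j$ and $j-1$ in some order. For a homogeneous polynomial, the ratio $\|\one_Ef\|^2/\|f\|^2$ is the same on $\Sp$ as in Gaussian space, and these polynomials lie in $\Ran\one(\mathcal N\le j)$. Suppose the ratio exceeds $\varepsilon/2$ on a $k$-dimensional space of polynomials of one of the two degrees. Then $e^{-\tau\mathcal N/2q}\one_Ee^{-\tau\mathcal N/2q}$ has $k$ eigenvalues above $\frac\varepsilon2e^{-\tau j/q}$. By \eqref{eq:loop},
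\[
k\le(2/\varepsilon)^qe^{\tau j}(1-e^{-\tau})^{-d}\sigma(E)^{q/3}.
\]
We combine the two parities by the triangle inequality, and use \eqref{eq:stirling} and $\tau\le2q$.
\end{proof}

\subsection{Products of spherical harmonics}
Nelson's hypercontractive inequality \cite{Nelson}, applied to homogeneous harmonic polynomials, and duality give
\begin{equation}\label{eq:hyper}
\|P_kf\|_4\le3\|P_kf\|_2,\qquad\|P_kf\|_2\le3\|f\|_{4/3}\qquad(k=1,2).
\end{equation}
The next lemma says that multiplication by $f$ couples the degrees $l$ and $l+k$ mainly through $P_kf$.

\begin{lemma}\label{lem:HS}
Let $k\in\{0,1,2\}$ and $P_kf=0$. Then $\|P_{l+k}fP_l\|_{\rm HS}^2\le C\,\frac{l+1}d\,m_l\|f\|_2^2$.
\end{lemma}

\begin{proof}
The kernel of $P_j$ is $m_jG_j(\omega\cdot\omega')$, where $G_j$ is the Gegenbauer polynomial with $G_j(1)=1$. By the Funk--Hecke formula, the left side equals
\[
\sum_j\|P_jf\|_2^2\;m_lm_{l+k}\int G_jG_lG_{l+k},
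\]
where we integrate with respect to the law of $t=\omega_1$. The integral vanishes unless $j\ge k$ and $j-k$ is even. So only $j\ge k+2$ contributes. Laplace's formula reads $G_j(t)=\mathbb E(t+i\sqrt{1-t^2}\,\eta)^j$, where $\eta$ is a coordinate of a uniform point on the unit sphere of $\R^{d-1}$. For $j\ge k+2$ it gives
\[
|G_j(t)|\le\mathbb E(t^2+\eta^2)^{k/2+1}\le C\big(|t|^{k+2}+d^{-k/2-1}\big).
\]
The orthonormal polynomials $Y_j=\sqrt{m_j}\,G_j$ satisfy $tY_j=b_{j+1}Y_{j+1}+b_jY_{j-1}$ with
\[
b_j^2=\frac{j(j+d-3)}{(2j+d-2)(2j+d-4)}\le\frac jd.
\]
Hence $\|G_jY_l\|_2\le C((l+1)/d)^{k/2+1}$. The Cauchy--Schwarz inequality and the bound $m_{l+k}\le Cm_l(d/(l+1))^k$ finish the proof.
\end{proof}

\subsection{An effective operator for one cluster}
The shift of a cluster will be bounded from below by
\[
\mathcal E(U):=\int U\,d\sigma-0.36\,\|U\|_2^2-0.21\,\|P_2U\|_2^2-2\,\|P_1U\|_2^2.
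\]
This functional does not depend on $l$.

\begin{proposition}\label{prop:sphere}
There is an absolute constant $\varrho_0>0$ with the following property. Let $U$ be bounded and $\varrho:=\int(\cosh2U-1)\,d\sigma\le\varrho_0$. Then there is a subspace of $H^1(\Sp)$ of codimension at most $n_{l-1}+n_l\varrho/d^3$ on which $P_{<l}a=0$ and
\[
\langle a,(X+U)a\rangle\ge\big\langle P_la,(\mathcal E(U)+T-T')P_la\big\rangle+\tfrac1{10}\|P_{>l}a\|^2.
\]
Here $T$ and $T'$ are symmetric operators on $\Ran P_l$ with $\Tr T=0$, $T'\ge0$ and
\begin{equation}\label{eq:TT}
\|T\|_{\rm HS}^2+\Tr T'\le C\,\frac{l+1}d\,m_l\,\varrho.
\end{equation}
\end{proposition}

The difficulty is that $U$ may have deep wells, which harmonics of large degree can resolve. The following lemma shows that few of them do.

\begin{lemma}\label{lem:upper}
Under the same assumptions, there is a subspace of $H^1(\Sp)\cap\Ran P_{>l}$ of codimension at most $n_l\varrho/d^3$ on which
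\[
\langle K,(X+U)K\rangle\ge0.9\,\|P_{l+1}K\|^2+1.9\,\|P_{l+2}K\|^2+2.9\,\|P_{>l+2}K\|^2.
\]
\end{lemma}

\begin{proof}
We may assume $\varrho>0$. Put $M=\frac14\log(1/\varrho)$, which is large, and $A=10^{-4}M$. Let
\[
E=\{|U|>\tfrac1{20}\},\qquad F_0=|U|\one_E,\qquad F_1=(|U|+M)\one_E.
\]
Then $U\ge-F_0-\frac1{20}$ and $\int_Ee^{2F_1}d\sigma\le C\varrho^{1/2}\le1$. By Lemma \ref{lem:trace} (1), the operator $X+A-F_1$ has at most $d\,n_le^{-\tau A}2^{\tau/2}$ negative eigenvalues. Thus
\begin{equation}\label{eq:first}
\langle f,F_1f\rangle\le\langle f,(X+A)f\rangle
\end{equation}
on a subspace whose codimension is negligible with respect to $\varrho$.

We also need a bound for $F_1^2$. For $k\ge0$, let $M_k=2^kM$ and $E_k=\{M_k\le F_1<2M_k\}$, so that $\sigma(E_k)\le e^{-2M_k}$. Apply Lemma \ref{lem:trace} (2) to $E_k$ and $\one(X\le M_k/10)f$, with $\varepsilon=e^{-M_k/10}$. The total number of conditions on $f$ is at most $d\,n_l\sum_ke^{-\lfloor\tau\rfloor M_k/3}$, which is negligible. Under these conditions,
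\begin{equation}\label{eq:second}
\begin{split}
\|F_1f\|^2&\le8\sum_kM_k^2\Big(e^{-M_k/10}\|f\|^2+\|\one(X>M_k/10)f\|^2\Big)\\
&\le\frac{\|f\|^2}{1600}+1100\,\|X\one(X>M/10)f\|^2.
\end{split}
\end{equation}

Split $K=K_1+K_2$ with $K_2=\one(X>M/10)K$. On $\Ran\one(X>M/10)$, define $J=((X-A)/(X+A))^{1/2}$, so that $0\le1-J\le2A/X$. We require \eqref{eq:first} for $JK_2$, and \eqref{eq:second} for $K_1$ and $(1-J)K_2$. This is a negligible number of linear conditions on $K$. The pointwise inequality $F_0(s+t)^2\le F_1s^2+F_1^2t^2/M$ gives
\begin{align*}
\langle K_2,F_0K_2\rangle&\le\langle JK_2,F_1JK_2\rangle+\frac1M\|F_1(1-J)K_2\|^2\\
&\le\langle K_2,(X-A)K_2\rangle+\frac{1+4400A^2}M\|K_2\|^2\le\langle K_2,(X-3)K_2\rangle.
\end{align*}
Moreover,
\[
\langle K,F_0K\rangle-\langle K_2,F_0K_2\rangle\le2\|F_1K_1\|\,\|K\|\le\tfrac1{20}\|K\|^2.
\]
Altogether, $\langle K,(X+U)K\rangle\ge\langle K_1,XK_1\rangle+3\|K_2\|^2-\frac1{10}\|K\|^2$.
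\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sphere}]
Let $a=G+K$, with $G\in\Ran P_l$ and $K$ as in Lemma \ref{lem:upper}. Completing the square in $K$, we find
\[
\langle a,(X+U)a\rangle-\frac{\|K\|^2}{10}\ge\langle G,UG\rangle-\frac{\|P_{l+1}UG\|^2}{0.8}-\frac{\|P_{l+2}UG\|^2}{1.8}-\frac{\|P_{>l+2}UG\|^2}{2.8}.
\]
The three subtracted terms add up to at most
\[
0.36\,\|UG\|^2+0.2\,\|P_{l+2}UG\|^2+\|P_{l+1}UG\|^2.
\]
Write $U_k=P_kU$. Then
\begin{align*}
\|P_{l+2}UG\|^2&\le1.05\,\|U_2G\|^2+21\,\|P_{l+2}(U-U_2)G\|^2,\\
\|P_{l+1}UG\|^2&\le2\,\|U_1G\|^2+2\,\|P_{l+1}(U-U_1)G\|^2.
\end{align*}
The function $W=U-0.36\,U^2-0.21\,U_2^2-2U_1^2$ has mean $\mathcal E(U)$. So the claimed inequality holds with
\[
T=P_l(W-\mathcal E(U))P_l,\qquad T'=5\sum_{k=1}^2P_l(U-U_k)P_{l+k}(U-U_k)P_l.
\]
We have $\Tr T=0$ because the kernel of $P_l$ is constant on the diagonal. Finally, $\|U\|_2^2+\|W\|_2^2\le C\varrho$ by \eqref{eq:hyper}, and \eqref{eq:TT} follows from Lemma \ref{lem:HS}.
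\end{proof}

\section{Eigenvalue sums for sets close to the ball}\label{sec:local}

In this section, $\Omega$ is open, $|\Omega|=|\B|$ and $\A(\Omega)\le\varepsilon_0$, where $\varepsilon_0$ is a sufficiently small absolute constant. We set
\[
R:=1+2d^{-1/2},\qquad g:=(d-2)/R^2,\qquad\rho:=2^{1/d}.
\]

\subsection{The potential associated with a set}
For $I\subset(0,\infty)$, let $\vol I=d\int_Ir^{d-1}dr$. For $\omega\in\Sp$, put
\[
\Omega_\omega=\{r>0:r\omega\in\Omega\},\qquad I_\omega=\Omega_\omega\cup(0,\tfrac12),\qquad v=\vol I_\omega,\qquad\kappa=\vol(I_\omega\setminus\Omega_\omega).
\]
Then $0\le\kappa\le2^{-d}$ and $\int v\,d\sigma=1+\bar\kappa$, where $\bar\kappa=\int\kappa\,d\sigma$. We treat the core $\{r<1/2\}$ separately because eigenfunctions with $l\ge1$ vanish at the origin. Only the first eigenvalue will be used to pay for holes there.

A direction is \emph{tame} if $v\le d$, and \emph{wild} otherwise. Define
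\[
y:=\begin{cases}\vol\big(I_\omega\cap(0,v^{1/d})\big)&\text{if $\omega$ is tame},\\ \min(v,R^d)&\text{if $\omega$ is wild},\end{cases}\qquad V:=\min\big(1,-\tfrac12\log y\big).
\]
Thus $y\le v$ and $-\sqrt d\le V\le1$. The distance of $\Omega$ from $\B$ will be measured by
\[
\delta:=\int\delta_\omega\,d\sigma,\qquad\text{where}\quad\delta_\omega:=D+(v-y)+\kappa,\quad D:=V+\frac{y-1}2.
\]
If $V<1$, then $D=(e^{-2V}-1+2V)/2$, and $D/V^2$ is a decreasing function of $V$. If $V=1$, then $D\ge1/2$. This gives the elementary inequalities
\begin{equation}\label{eq:elem}
\begin{gathered}
0.36\,V^2+0.21\,V^2\one_{\{|V|\le1/2\}}\le0.8\,D,\qquad\cosh2V-1+(y-2)_+\le CD,\\
D\le C|y-1|,\qquad|y-1|\le C(\sqrt D+D).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:center}
After a translation of $\Omega$, the following hold.
\begin{enumerate}
\item $c\A(\Omega)^2\le\delta\le C\A(\Omega)^{1/4}$.
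\item $|\Omega\setminus\rho\B|\le C\delta|\B|$.
\item $\mathcal E(V)\ge\delta/5-\bar\kappa-C\delta^{5/4}$ and $|\int V\,d\sigma|\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta(z)=d\,(1-\min(|z|,\rho))$. Translate $\Omega$ so that $\int_\Omega\Theta$ is maximal. This is possible because $\Theta$ equals its minimum outside $\rho\B$. The first order condition is $\int_{\Omega\cap\rho\B}z/|z|\,dz=0$. In terms of $v_\rho(\omega)=\vol(\Omega_\omega\cap(0,\rho))\in[0,2]$, it reads
\begin{equation}\label{eq:center}
P_1v_\rho=0.
\end{equation}
For every set $E$ with $|E|=|\B|$, we have $\int_\B\Theta-\int_E\Theta=\int_{E\triangle\B}|\Theta|$. Also $\int_\B\Theta^2\le2|\B|$, and $|\Theta|\le1$ outside $\B$. Comparison with the translate that realizes the asymmetry gives $\int_{\Omega\triangle\B}|\Theta|\le C\A(\Omega)^{1/2}|\B|$. Since $|\{|\Theta|<t\}|\le Ct|\B|$ for $t\le1/2$, we conclude that $|\Omega\triangle\B|\le C\A(\Omega)^{1/4}|\B|$.

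(1) Let $s=\vol(I_\omega\triangle(0,1))$, so that $\int(s+\kappa)\,d\sigma=|\Omega\triangle\B|/|\B|$ and $|v-1|\le s$. On tame rays, $\vol(I_\omega\triangle(0,v^{1/d}))=2(v-y)$. Hence
\[
v-y\le s,\qquad|y-1|\le2s,\qquad s\le3(v-y)+|y-1|.
\]
On wild rays, both $s$ and $\delta_\omega$ are comparable to $v$. By \eqref{eq:elem}, in both cases $c\delta_\omega\le s+\kappa\le C(\sqrt{\delta_\omega}+\delta_\omega)$. Integration gives (1).

(2) On tame rays, the volume of $\Omega_\omega\setminus(0,\rho)$ is at most $(v-y)+(v-2)_+$. On wild rays it is at most $v$. By \eqref{eq:elem}, both are at most $C\delta_\omega$. This proves (2), and it also shows that $|v_\rho-y|\le C\delta_\omega$.

(3) The volume constraint gives
\begin{equation}\label{eq:meanV}
\int V\,d\sigma=\int D\,d\sigma+\frac12\int(v-y)\,d\sigma-\frac{\bar\kappa}2.
\end{equation}
The function $f=V+(v_\rho-1)/2=D+(v_\rho-y)/2$ satisfies $|f|\le C\delta_\omega$ and $|f|\le|V|+1/2$. Therefore $|f|^{4/3}\le C(|f|+V^2)\le C\delta_\omega$. By \eqref{eq:center} and \eqref{eq:hyper},
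\[
\|P_1V\|_2=\|P_1f\|_2\le C\delta^{3/4}.
\]
In the same way,
\[
\|P_2V\|_2\le\|V\one_{\{|V|\le1/2\}}\|_2+3\|V\one_{\{|V|>1/2\}}\|_{4/3}\le\|V\one_{\{|V|\le1/2\}}\|_2+C\delta^{3/4}.
\]
Now (3) follows from \eqref{eq:meanV} and the first inequality in \eqref{eq:elem}.
\end{proof}

We keep this translation from now on. It does not depend on $l$.

\subsection{The radial inequality}
Fix $l$. Define $\vartheta=O(d^{-1/2})$ by $4\mu_l/d=(1+\vartheta)g$, and let $p_l=e^{d/50}$ for $l=0$ and $p_l=0$ otherwise. The potential that we use is the small modification
\begin{equation}\label{eq:U}
U:=(1+\vartheta)V-C_1\min\Big(1,\frac{4V^2}{\log^2d}\Big)+p_l\kappa
\end{equation}
of $V$, where $C_1\ge1$ is a large absolute constant. We also put $U^\perp=2L$ on tame rays and $U^\perp=U$ on wild rays.

For $w\in L^2(0,R)$, write $a=\langle w,\varphi\rangle$ and $w^\perp=w-a\varphi$. Let $\Pi$ be the orthogonal projection onto the span of $\varphi$ and the functions $\sin(\pi kr/R)$, $1\le k\le d^2$. Finally, let
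\[
q[w]=h_l[w]-\mu_l\|w\|^2,\qquad\varpi(r)=r^{-2}-R^{-2}.
\]

\begin{lemma}\label{lem:ray}
For every $\omega\in\Sp$ and $w\in H^1_0(\Omega_\omega\cap(0,R))$,
\[
q[w]-3d\int_1^Rw^2\,dr-\Lambda_l\langle w^\perp,\varpi w^\perp\rangle\ge g\Big(Ua^2+U^\perp\|\Pi w^\perp\|^2+2L\|(1-\Pi)w\|^2\Big).
\]
\end{lemma}

\begin{proof}
\textbf{Tame rays:} Let $r_*=1-d^{-2/3}$. Write $w=w_1+w_2$, where $w_1$ is the restriction of $w$ to the component $(b_0,b)$ of $I_\omega$ that contains $r_*$. If there is no such component, then $w_1=0$ and the corresponding terms below are absent. Since $v\le d$, the set $I_\omega\cap(1,\infty)$ has length at most $2d^{-1}\log d$.

On each of the other components, $q\ge cd^{4/3}\|\cdot\|^2$. For components in $(0,r_*)$, this holds because $h_l\ge\mu_l/r_*^2$. Components in $(r_*,1+2d^{-1}\log d)$ have length at most $(1+o(1))d^{-2/3}$, and there $\alpha_l/r^2\ge\mu_l-3d^{4/3}$. The remaining components have length at most $2d^{-1}\log d$, and $\alpha_l/R^2\ge\mu_l-Cd^{3/2}$. Together with $\alpha_l\|w_2/r\|^2\le h_l[w_2]$, this gives
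\begin{equation}\label{eq:w2}
q[w_2]\ge cd^{4/3}\|w_2/r\|^2.
\end{equation}

Next, let $\beta=d\log b\in[-2d^{1/3},2\log d]$ and $\zeta=(b_0/b)^d$. Put $\varphi_b(r)=b^{-1/2}\varphi(r/b)$ and $f=w_1-\langle w_1,\varphi_b\rangle\varphi_b$. We use the spectral gap \eqref{eq:bessel} on $(0,b)$, the bound $\alpha_l\|f/r\|^2\le h_l[f]$, and $b^{-2}-1\ge-2\beta/d$. They yield
\begin{equation}\label{eq:w1}
q[w_1]\ge-g(1+\vartheta)\frac\beta2\|w_1\|^2+cd^{4/3}\|f/r\|^2.
\end{equation}
The function $w_1$ vanishes on $(0,b_0)$, and either $b_0=0$ or $b_0\ge1/2$. So the Cauchy--Schwarz inequality and Lemma \ref{lem:profile} give
\begin{equation}\label{eq:hole}
\|f\|^2\ge\|w_1\|^2\int_0^{b_0}\varphi_b^2\,dr\ge\frac\zeta3\|w_1\|^2.
\end{equation}
Differentiating $\varphi_b$ in $b$ and using \eqref{eq:phi}, we get $\|(\varphi_b-\varphi)/r\|\le Cd^{2/3}|\log b|=Cd^{-1/3}|\beta|$. By \eqref{eq:phi}, the map $w\mapsto w^\perp$ is also uniformly bounded in the norm $\|w/r\|$. Therefore
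\begin{equation}\label{eq:perp}
\|w^\perp/r\|^2\le C\big(\|f/r\|^2+\|w_2/r\|^2+d^{-2/3}\beta^2\|w_1\|^2\big).
\end{equation}
Since $Ld=o(d^{4/3})$, the inequalities \eqref{eq:w2}--\eqref{eq:perp} combine to
\[
q[w]\ge10Ld\,\|w^\perp/r\|^2+2g\|w_2\|^2+g\big(\Gamma(-\beta/2)+d^{1/4}\zeta\big)\|w_1\|^2,
\]
where $\Gamma(t)=(1+\vartheta)t-CLd^{-2/3}t^2$. For $|t|\le2d^{1/3}$, the slope of $\Gamma$ lies in $[1/2,2]$.

We claim that $\Gamma(-\beta/2)+d^{1/4}\zeta\ge\Gamma(V)$. If $\zeta\ge1/4$, the left side exceeds $2$, while $\Gamma(V)\le2$. If $\zeta<1/4$, we use $v\ge b^d-b_0^d$ to obtain
\[
y\ge\min(v,b^d)-b_0^d\ge e^\beta(1-2\zeta).
\]
Hence $V\le-\beta/2+2\zeta$, and the claim follows from the slope bound.

On tame rays, $|V|\le\frac12\log d$, and so $\Gamma(V)\ge U-p_l\kappa$. We have shown that
\[
q[w]\ge g(U-p_l\kappa)\big(a^2+\|w^\perp\|^2\big)+10Ld\,\|w^\perp/r\|^2.
\]
On $I_\omega\setminus\Omega_\omega$ we have $w^\perp=-a\varphi$, so $p_l\kappa a^2\le\|w^\perp\|^2$ by Lemma \ref{lem:profile}. Also $w=w^\perp$ on $(1,R)$, $|U|\le C\log d$ and $\Lambda_l\le2Ld$. The term $10Ld\,\|w^\perp/r\|^2$ therefore covers all the remaining terms in the assertion.

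\textbf{Wild rays:} Apply the Faber--Krahn inequality to $\{z:|z|\in I_\omega\cap(0,R)\}$, whose volume is at most $y|\B|$. Using also \eqref{eq:gaps}, we obtain
\[
q[w]\ge\big(\mu_0y^{-2/d}+\Lambda_lR^{-2}-\mu_l\big)\|w\|^2\ge\big(g(1+\vartheta)V-d\big)\|w\|^2.
\]
Directly from the definition of $q$, we also have
\[
q[w]\ge\|w'\|^2+\alpha_l\langle w,\varpi w\rangle-Cd^{3/2}\|w\|^2.
\]
We average these bounds with weights $1-d^{-1/2}$ and $d^{-1/2}$. Since $V<0$ and $\|w'\|^2\ge d^4\|(1-\Pi)w\|^2$, this gives
\[
q[w]\ge\big(g(1+\vartheta)V-Cd\big)\|w\|^2+2\Lambda_l\langle w,\varpi w\rangle+d^3\|(1-\Pi)w\|^2.
\]
By \eqref{eq:phi}, $\langle\varphi,\varpi\varphi\rangle\le Cd^{-1/2}$. Thus $\Lambda_l\langle w^\perp,\varpi w^\perp\rangle\le2\Lambda_l\langle w,\varpi w\rangle+d\|w\|^2$. On wild rays, the minimum in \eqref{eq:U} equals $1$. So the assertion holds if $C_1$ is large enough.
\end{proof}

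\subsection{Lower bounds for eigenvalue clusters}
We now combine the radial inequality with the results on the sphere.

\begin{proposition}\label{prop:local}
Let $|\Omega|=|\B|$, $\A(\Omega)\le\varepsilon_0$ and $0\le l\le L$.
\begin{enumerate}
\item We have $\sum_{k=1}^{n_l}\big(\lambda_k(\Omega)-\lambda_k(\B)\big)\ge c\,d\,n_l\,\delta$.
\item If $\A(\Omega)=\varepsilon_0$, then $e_k(\Omega)\ge l+c_2$ for all $k>C_2(l+1)n_l/d$. Here $c_2$ and $C_2$ are positive absolute constants.
\end{enumerate}
\end{proposition}

\begin{proof}
We first compare $U$ with $V$. We have $|U|\le|V|+C$, $|U-V|\le o(1)|V|+p_l\kappa$ and $(p_l\kappa)^2\le o(1)\kappa$. Therefore \eqref{eq:elem} and Lemma \ref{lem:center} give $\int(\cosh2U-1)\,d\sigma\le C\delta$, $\|U-V\|_2^2=o(1)\delta$ and $\int(U-V)\,d\sigma=p_l\bar\kappa+o(1)\delta$. For small $\varepsilon_0$, Proposition \ref{prop:sphere} applies to $U$, and
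\[
\mathcal E(U)\ge\eta_l:=\frac\delta{10}+(p_l-1)\bar\kappa,\qquad\eta_l\le\frac1{20}.
\]

Choose radial functions $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $r\le1+d^{-1/2}$, $\chi_1=0$ for $r\ge R$, and $|\nabla\chi_1|^2+|\nabla\chi_2|^2\le3d$. Let $u\in H^1_0(\Omega)$ and $u_i=\chi_iu$. The IMS formula gives
\[
\|\nabla u\|^2\ge\Big(\|\nabla u_1\|^2-3d\,\|u_1\one_{\{r>1\}}\|^2\Big)+\Big(\|\nabla u_2\|^2-3d\,\|u_2\|^2\Big).
\]
We now impose linear conditions on $u$.

The function $u_2$ lies in $H^1_0(\Omega\setminus\rho\overline\B)$. By Lemmas \ref{lem:heat} and \ref{lem:center} (2), this set has at most $2e^{\tau(l+5)+x}(C\delta)^{\tau/2}$ eigenvalues below $\mu_l+4d$. By \eqref{eq:stirling}, this number is negligible with respect to $\delta$. After that many conditions, the second bracket is at least $(\mu_l+d)\|u_2\|^2$.

For the first bracket, let $w=r^{(d-1)/2}u_1$ and $a(\omega)=\langle w(\cdot,\omega),\varphi\rangle$. In polar coordinates,
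\[
\|\nabla u_1\|^2-\mu_l\|u_1\|^2=\int q[w(\cdot,\omega)]\,d\sigma+g\langle w,Xw\rangle+\langle w,\varpi(\mathcal L-\Lambda_l)w\rangle.
\]
We require $a$ to lie in the subspace of Proposition \ref{prop:sphere}. Then $P_{<l}w=P_{<l}w^\perp$, so the last term is at least $-\Lambda_l\langle w^\perp,\varpi w^\perp\rangle$. We integrate Lemma \ref{lem:ray} over $\Sp$; the integrated inequality extends from test functions to $H^1_0(\Omega\cap R\B)$ by Hardy's inequality. It follows that the first bracket is at least $\mu_l\|u_1\|^2$ plus $g$ times
\[
\langle a,(X+U)a\rangle+\langle\Pi w^\perp,(X+U^\perp)\Pi w^\perp\rangle+\langle(1-\Pi)w,(X+2L)(1-\Pi)w\rangle.
\]
In the third term, $X+2L\ge1$. The second term involves at most $d^2$ copies of $X+U^\perp$. On wild rays $e^{-2U}\le Cy\le CD$, so $\int e^{-2U^\perp}d\sigma\le e^{-4L}+C\delta$. By Lemma \ref{lem:trace} (1) and $n_l\le2d^L$, the number of eigenvalues of $X+U^\perp$ below $1$ is at most
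\[
d^2n_l\big(e^{-4L}+C\delta\big)^{\tau/2}\le\tfrac12+d^2n_l(2C\delta)^{\tau/2}.
\]
Being an integer, this number is at most twice the last term. So a negligible number of conditions makes the second term at least $\|\Pi w^\perp\|^2$.

In total we have imposed at most $n_{l-1}+N$ conditions, with an integer $N\le n_l\delta/d^2$. Under them, with $G=P_la$,
\[
\|\nabla u\|^2-\mu_l\|u\|^2\ge g\Big(\langle G,(\eta_l+T-T')G\rangle+\tfrac1{10}\big(\|u\|^2-\|G\|^2\big)\Big).
\]
Let $t_1\le\dots\le t_{m_l}$ be the eigenvalues of $T-T'$. Since $\|G\|\le\|u\|$, the min-max principle gives
\begin{equation}\label{eq:individual}
\lambda_{n_{l-1}+N+i}(\Omega)\ge\mu_l+g\big(\eta_l+\min(t_i,\tfrac1{20})\big),\qquad1\le i\le m_l.
\end{equation}

(1) From $(t-\frac1{20})_+\le5t^2$ and \eqref{eq:TT}, we get
\[
\sum_i\min(t_i,\tfrac1{20})\ge-\Tr T'-5\|T\|_{\rm HS}^2\ge-o(1)\,m_l\delta.
\]
For the first $N$ eigenvalues of the cluster, we use only $\lambda_k(\Omega)\ge\mu_0\ge\mu_l-(l+1)d$. For the others we use \eqref{eq:individual}. This gives
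\[
\sum_{k=n_{l-1}+1}^{n_l}\big(\lambda_k(\Omega)-\mu_l\big)\ge g\,m_l\big(\eta_l-o(1)\delta\big)-N(l+2)d\ge g\,m_l\Big(\frac\delta{20}+(p_l-1)\bar\kappa\Big).
\]
We sum this over the clusters $0,\dots,l$. The total coefficient of $g\bar\kappa$ is $e^{d/50}-n_l$, which is positive. This proves (1).

(2) Now $\delta\ge c\varepsilon_0^2$, while $\bar\kappa\le2^{-d}$. By \eqref{eq:TT},
\[
\#\{i:t_i<-\delta/20\}\le(40/\delta)^2\|T\|_{\rm HS}^2+(40/\delta)\Tr T'\le C\varepsilon_0^{-2}(l+1)m_l/d.
\]
Also $n_{l-1}+N\le3(l+1)n_l/d$. The claim follows from \eqref{eq:individual} and \eqref{eq:gaps}.
\end{proof}

\section{Eigenvalue sums for sets far from the ball}\label{sec:global}

Let $l_0=\lceil2d^{1/3}/\log d\rceil$. By \eqref{eq:mult}, $n_{l_0}\ge\exp(d^{1/3})$. So the indices in case (2) of Theorem \ref{thm:main} are of the form $n_l$ with $l\le l_0$.

\subsection{A gain in the heat trace}

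\begin{proposition}\label{prop:gain}
There is an absolute constant $\gamma\in(0,1/2)$ with the following property. If $|\Omega|=|\B|$, $\A(\Omega)\ge\varepsilon_0$ and $1\le x\le l_0+1$, then $Z(\Omega,x)\le d^{-2\gamma}e^x$.
\end{proposition}

\begin{proof}
Suppose first that $\A(\Omega)=\varepsilon_0$. Let $k_j=C_2(j+1)n_j/d$. Then $k_0<1$ and $k_{j+1}\le3C_2d^j/j!$ for $j<L$. We apply Proposition \ref{prop:local} (2) on each range $k_j<k\le k_{j+1}$. For $k>k_L$ we have $e_k\ge L$, so $e^{-\tau e_k}\le e^{-L}e^{-(\tau-1)e_k}$. Thus
\[
Z(\Omega,x)\le3C_2e^{-c_2\tau}\sum_{j\ge0}\frac{x^j}{j!}+e^{-L}Z(\Omega,ex)\le3C_2d^{-2c_2/3}e^x+2e^{ex-L}.
\]
The last term is at most $1/d$. This proves the claim in this case.

Now let $\A(\Omega)>\varepsilon_0$. For an open half-space $H$, let $\Omega'$ be the reflection of $\Omega$ in $\partial H$. The polarization
\[
\Omega^H=\big((\Omega\cup\Omega')\cap H\big)\cup(\Omega\cap\Omega')
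\]
is open and has the same volume as $\Omega$. We use two known facts.

First, for a non-increasing kernel $k\ge0$, the cyclic integral $\int_{E^m}\prod_ik(|z_i-z_{i+1}|)\,dz$ does not decrease when $E$ is polarized \cite[Section 2]{BS}. Apply this to Gaussian kernels and compact sets $E\subset\Omega$, let $m\to\infty$ through powers of two, and then exhaust $\Omega$. By the Brownian bridge formula for the heat trace, $Z(\Omega,x)\le Z(\Omega^H,x)$.

Second, there is a sequence of half-spaces for which the iterated polarizations of $\Omega$ converge in measure to a ball \cite{BrS,VS}.

Each polarization in this sequence can be reached continuously in measure, by sliding $\partial H$ in from infinity (compare \cite{Sol}). The asymmetry is continuous along the resulting path. Hence some finite iterated polarization of $\Omega$ has asymmetry exactly $\varepsilon_0$. Its heat trace is at least that of $\Omega$, and the first case applies to it.
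\end{proof}

\subsection{From the heat trace to the counting function}
The obvious bound $\#\{k:e_k<E\}\le e^{\tau E}Z(\Omega,x)$ loses the factor $\sqrt x$ in \eqref{eq:stirling}, which can outweigh the gain $d^{-2\gamma}$. We recover this factor from the sum rules that underlie the universal inequalities of Yang and of Harrell and Stubbe \cite{HS}. For the ball, the weights $e^{-\tau e_k}$ give the levels an approximately Poisson distribution with mean $x$. The argument is modeled on the Stein--Chen identity for that distribution.

\begin{proposition}\label{prop:count}
Let $|\Omega|\le|\B|$, $1\le x\le d^{1/3}/3$ and $E\in\R$. Then
\[
\#\{k:e_k(\Omega)<E\}\le\frac{C\tau^4}{\sqrt x}\,e^{\tau E}\Big(Z(\Omega,x)+\frac{e^x}d\Big).
\]
\end{proposition}

\begin{proof}
By exhaustion we may assume that $\Omega$ is bounded. Let $(u_k)$ be a real orthonormal eigenbasis, and put $p_{ij}=4d^{-2}|\int u_i\nabla u_j|^2$. The functions $z_mu_i$ lie in $H^1_0(\Omega)$ and satisfy $(-\Delta-\lambda_i)(z_mu_i)=-2\partial_mu_i$. So $p_{ij}=0$ if $e_i=e_j$, and Parseval's identity gives
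\begin{equation}\label{eq:sumrules}
\sum_jp_{ij}=\frac{4\lambda_i}{d^2},\qquad\sum_{j:\,e_j\ne e_i}\frac{p_{ij}}{e_j-e_i}=1.
\end{equation}
The second series converges absolutely, with a bound $C(\Omega)\sqrt{\lambda_i}$.

Let $\psi$ be equal, on each component of $\Omega$, to the positive ground state of that component. Put $a_{ij}=d^{-1/2}\int u_i(\nabla u_j-u_j\nabla\log\psi)$. The ground state representation, the Faber--Krahn inequality and Bessel's inequality give
\begin{equation}\label{eq:down}
\sum_i|a_{ij}|^2\le e_j,\qquad\text{while}\quad p_{ij}=\frac1d|a_{ij}-a_{ji}|^2.
\end{equation}

Let $f_k=\min(1,e^{-\tau(e_k-E)})$. Symmetrizing the second sum rule, we get
\begin{equation}\label{eq:sym}
\sum_kf_k=\sum_{e_i<e_j}p_{ij}\,\frac{f_i-f_j}{e_j-e_i}.
\end{equation}
Only pairs with $e_j>E$ contribute. For such a pair, let $s=e_j-\max(e_i,E)$. Then $f_j=f_ie^{-\tau s}$, and the quotient in \eqref{eq:sym} is at most $f_i\min(\tau,1/s)$. We use the bound $\tau f_i$ when $s<1/2$. For $s\ge1/2$ we use
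\[
\frac1s\le1-\frac1\tau+\frac1\tau e^{-\tau(s-1)}.
\]
This holds for $\tau\ge4$. For $s\ge1$ it follows from $1-e^{-t}\le2t/(2+t)$, and for $s\le1$ from $e^t\ge1+t+t^2/2$, both for $t\ge0$. We insert these bounds in \eqref{eq:sym}, use the first sum rule, and multiply by $\tau$. The result is
\[
\sum_kf_k\le\tau\sum_kf_k\Big(\frac{4\lambda_k}{d^2}-1\Big)+e^\tau\sum_{s\ge1/2}p_{ij}f_j+\tau^2\sum_{s<1/2}p_{ij}f_i.
\]
We estimate the three terms. In the first, $0\le4\lambda_k/d^2-1\le Cd^{-2/3}+4e_k/d$. For the other two, note that $e^\tau=d/x$ and $e^{-\tau/2}\le1/x$, since $x^3\le d$. In the second term we use $f_j\le f_i/x$ and
\[
|a_{ij}-a_{ji}|^2\le(1+x^{-1/2})|a_{ij}|^2+2\sqrt x\,|a_{ji}|^2.
\]
In the third we use $f_i\le e^{\tau/2}f_j$. By \eqref{eq:down},
\begin{align*}
e^\tau\sum_{s\ge1/2}p_{ij}f_j&\le\sum_{e_k>E}f_k\frac{e_k}x+\frac3{\sqrt x}\sum_kf_k\frac{e_k}x,\\
\sum_{s<1/2}p_{ij}f_i&\le\frac{4e^{\tau/2}}d\sum_kf_ke_k\le\frac4x\sum_kf_k\frac{e_k}x.
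\end{align*}
Subtract $\sum_{e_k>E}f_k$ from both sides, and put $y_k=(e_k-x)/\sqrt x$. We arrive at
\[
\#\{k:e_k\le E\}\le\frac{C\tau^2}{\sqrt x}\sum_kf_k\big(1+(y_k)_+\big)\le\frac{C\tau^4}{\sqrt x}\,e^{\tau E}\sum_ke^{-\tau e_k}\big(1+e^{y_k-\tau^2}\big).
\]
Finally, $e^{-\tau^2}\le1/d$, and Lemma \ref{lem:heat} gives
\[
\sum_ke^{-\tau e_k+y_k}=e^{-\sqrt x}Z\big(\Omega,xe^{1/\sqrt x}\big)\le2e^{x+1}.\qedhere
\]
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Let $n=n_l$ with $l\le l_0$, and scale so that $|\Omega|=|\B|$. Since $\lambda_n(\B)\le d^2$, it suffices to prove
\begin{equation}\label{eq:goal}
\frac1n\sum_{k=1}^n\big(\lambda_k(\Omega)-\lambda_k(\B)\big)\ge c\,d\,\A(\Omega)^2.
\end{equation}
If $\A(\Omega)\le\varepsilon_0$, this follows from Proposition \ref{prop:local} (1) and Lemma \ref{lem:center} (1). Otherwise, take $x=l+1$. Propositions \ref{prop:gain} and \ref{prop:count}, together with \eqref{eq:stirling}, give
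\[
\#\{k:e_k(\Omega)<E\}\le d^{-\gamma}\,n\,e^{\tau(E-l)}\qquad\text{for all }E\in\R.
\]
Letting $E$ decrease to $e_k(\Omega)$, we get $e_k(\Omega)\ge l+\gamma+\tau^{-1}\log(k/n)$. The mean of $\log(k/n)$ over $k\le n$ is at least $-1$. By \eqref{eq:gaps}, the mean of $\lambda_1(\Omega),\dots,\lambda_n(\Omega)$ is therefore at least $\mu_l+\gamma d/2$. Since $\A(\Omega)\le2$, this proves \eqref{eq:goal}.

For sharpness, consider the ellipsoids
\[
E_\varepsilon=\{(e^\varepsilon z_1,e^{-\varepsilon}z_2,z_3,\dots,z_d):z\in\B\}.
\]
As in \cite{LS,Baur}, we transplant orthonormal eigenfunctions $u_1,\dots,u_n$ of $\B$ to obtain
\begin{equation}\label{eq:ellipsoid}
\sum_{k=1}^n\big(\lambda_k(E_\varepsilon)-\lambda_k(\B)\big)\le\sum_{k=1}^n\Big((e^{-2\varepsilon}-1)\|\partial_1u_k\|^2+(e^{2\varepsilon}-1)\|\partial_2u_k\|^2\Big).
\end{equation}
For $n=n_l$, the span of these functions is rotation invariant. Hence
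\[
S_n(E_\varepsilon)\le S_n(\B)\big(1+4\varepsilon^2/d+O(\varepsilon^4)\big).
\]
By the Brunn--Minkowski inequality, the asymmetry of $E_\varepsilon$ is attained by the concentric ball. As $\varepsilon\searrow0$, this gives
\[
\A(E_\varepsilon)=\varepsilon d\int|\omega_1^2-\omega_2^2|\,d\sigma+O(\varepsilon^2)=\frac{4\varepsilon}\pi+O(\varepsilon^2).
\]
Both sharpness statements follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (2) is contained in Theorem \ref{thm:stab}. For completeness, we deduce (1) from \eqref{eq:ellipsoid}. Let $n_{l-1}<n<n_l$, so that $l\ge1$. By symmetry, the form $Q[u]=\|\partial_1u\|^2-\|\partial_2u\|^2$ has trace zero on every eigenspace of $\B$. For an eigenfunction $u$, Rellich's identity gives
\[
2Q[u]=\int_{\partial\B}(z_1^2-z_2^2)|\nabla u|^2.
\]
This is positive for the eigenfunction with angular part $(\omega_1+i\omega_3)^l$. So $Q$ does not vanish on the eigenspace of $\mu_l$. Choose a basis of this eigenspace that diagonalizes $Q$ with decreasing diagonal entries. Then $\sum_{k\le n}Q[u_k]>0$, and the right side of \eqref{eq:ellipsoid} is negative for small $\varepsilon>0$.
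\end{proof}

\end{document}
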